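\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hk}{H_{\mathrm{kin}}}
\newcommand{\Es}{E_{\mathrm{sep}}}
\newcommand{\Er}{E_{\mathrm{RPA}}}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
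\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{The Lifshitz Formula for the Correlation Energy of Macroscopic Jellium Bodies: The Random Phase Approximation at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the random phase approximation gives the exact correlation energy between macroscopic pieces of jellium, at every density. We consider the Coulomb Hamiltonian on $\R^3$ with a positive background formed by several bodies whose sizes and distances are of order $\ell$. As $\ell\to\infty$, the ground state energy minus the lowest energy of states without correlations between the bodies converges to Lifshitz's formula for the van der Waals energy, with the Drude dielectric function. We also derive the surface plasmon frequencies of a body of arbitrary shape. Nothing is assumed about the strength of the interaction, the phase of the gas or the decay of correlations. In place of bosonization, the proof uses an adiabatic connection that penalizes the variance of the macroscopic charge.
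\end{abstract}

\tableofcontents

\section{Introduction}

The random phase approximation (RPA) of Bohm and Pines \cite{BP} treats the long-wavelength density fluctuations of an electron gas as harmonic oscillators. It predicts that the correlation energy is the shift of their zero-point energy. Gell-Mann and Brueckner \cite{GB} and Sawada, Brueckner, Fukuda and Brout \cite{SBFB} argued that this prediction becomes exact, up to an exchange term, when the density tends to infinity.

\medskip

The high density theory now has a rigorous counterpart. In the mean-field regime the correlation energy was computed for regular potentials in \cite{BNPSS1,BNPSS2,BPSS,CHN1}. For the Coulomb potential, Christiansen, Hainzl and Nam proved the upper bound in \cite{CHN2}, which is the starting point of this paper, and the lower bound in \cite{CHN3}. An upper bound for a dense Fermi gas in the thermodynamic limit was recently obtained in \cite{BLPS}. All these works expand around the Fermi state. At the density of an actual metal no such expansion is available, and even the phase of the ground state is mathematically unknown.

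\medskip

There is however one situation in which the RPA is believed to be exact at any density, namely when the correlations extend over macroscopic distances. These correlations cause the van der Waals attraction between material bodies. Lifshitz \cite{Lif} expressed it through the dielectric functions of the bodies, and van Kampen, Nijboer and Schram \cite{KNS} identified his formula with the zero-point energy of coupled surface plasmons \cite{Rit}. The RPA reproduces this non-additive formula, which is a main reason for its use in electronic structure theory \cite{LP,DG}. Lifshitz's theory takes the macroscopic description of the bodies as an input. The question is whether it follows from the Schr\"odinger equation.

\medskip

The existing rigorous theory of van der Waals forces concerns fixed atoms or molecules whose distance tends to infinity \cite{MS,LT,AS}, where second order perturbation theory is decisive. For macroscopic bodies there are derivations from models of harmonic atoms \cite{RN}, and from Mayer expansions in the regime dominated by thermal fluctuations \cite{BM}. Plasmons have been constructed for an effective quasi-bosonic Hamiltonian \cite{CHN4} and for the linearized Hartree equation \cite{NY}. Morchio and Strocchi \cite{MoSt} obtained the bulk plasma frequency from sum rules, for a regularized potential and under assumptions on the decay of correlations.

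\medskip

In this paper we derive the non-retarded, zero temperature Lifshitz formula from the many-body Coulomb Hamiltonian of jellium, for bodies of arbitrary shape and density. To our knowledge this is the first proof of an RPA formula for a correlation energy of the electron gas which involves neither high density nor weak coupling.

\medskip

The main difficulty is that we know almost nothing about the ground state. It may be a liquid, a crystal, or a superposition of many nearly degenerate states. Its charge fluctuations may therefore have a component at almost zero frequency which is much larger than the plasmon contribution, and no sum rule with a positive power of the frequency detects it. We do not exclude such a component. We show that it can be removed at a vanishing cost in energy, so that it does not contribute to the correlation energy.

\subsection{Main Result}

Let $b_1,\dots,b_M$, $M\ge2$, be nonzero, nonnegative, bounded measurable functions on $\R^3$ with disjoint compact supports. The basic example is $b_\alpha=\rho_\alpha1_{\Omega_\alpha}$ with arbitrary densities $\rho_\alpha>0$. We put
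\[
b=\sum_\alpha b_\alpha,\qquad b_\ell(x)=b(x/\ell),\qquad Z_\alpha=\ell^3\int b_\alpha,\qquad Z=\sum_\alpha Z_\alpha .
\]
Thus the bodies grow with $\ell$ while their densities stay fixed. With $v(x)=|x|^{-1}$ and $p_j=-i\nabla_j$, the Hamiltonian on $\bigwedge^NL^2(\R^3;\mathbb C^q)$, $q\ge1$ fixed, is
\begin{equation}
H_N=\Hk+V=\frac12\sum_{j=1}^Np_j^2+\sum_{i<j}v(x_i-x_j)-\sum_{j=1}^N(v*b_\ell)(x_j)+\frac12\int b_\ell\,(v*b_\ell).
\end{equation}
We assume that $|N-Z|\le C_0\ell^2$ for a fixed $C_0$, which includes the neutral case.

A correlation energy is measured from the best uncorrelated state. Fix bounded open sets $\Lambda_\alpha\supset\supp b_\alpha$ with smooth boundaries and disjoint closures, and define
\begin{equation}
\Es=\inf\Big\{\langle\Psi,H_n\Psi\rangle\ \Big|\ n\le N,\ \|\Psi\|=1,\ \Psi=\Psi_1\wedge\dots\wedge\Psi_M\Big\}.
\end{equation}
Here $\Psi_\alpha$ is an arbitrary many-electron wave function with all its electrons in $\ell\Lambda_\alpha$, and the $N-n$ missing electrons are thought of as being at infinity. The energy $\Es$ contains all correlations inside each body and all electrostatic effects, including charge transfer and mutual polarization. It omits only the correlations between different bodies.

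To state the RPA prediction, let $\mathfrak h=L^2(\R^3,b\,dx;\R^3)$ be the real Hilbert space of displacement fields. The \emph{plasmon operator} on $\mathfrak h$ is
\begin{equation}\label{eq:T}
T\xi=-\nabla\dv\big(v*(b\xi)\big)=4\pi\,\Pi(b\xi),
\end{equation}
where $\Pi$ is the orthogonal projection onto gradients in $L^2(\R^3;\R^3)$. It is self-adjoint, $0\le T\le4\pi\|b\|_\infty$, and $\frac12\langle\xi,T\xi\rangle$ is the Coulomb energy of the charge $-\dv(b\xi)$. The space $\mathfrak h$ is the direct sum of the spaces of the individual bodies. Let $T_0$ be the block diagonal part of $T$, and let $W=T-T_0$, which is of trace class (Lemma \ref{lem:kernel}).

\begin{thm}\label{thm:main}
As $\ell\to\infty$,
\[
\inf\sigma(H_N)=\Es+\Er+o(1),
\]
where $\Er\in(-\infty,0)$ is given by
\[
\Er=\frac1{2\pi}\int_0^\infty\tr F\Big((T_0+t^2)^{-\frac12}\,W\,(T_0+t^2)^{-\frac12}\Big)dt,\qquad F(x)=\log(1+x)-x .
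\]
\end{thm}

The proof also identifies the collective modes. Let $\mu=\sum_j\delta_{x_j}$ and $\nu=\mu-b_\ell$, and for a real function $f$ define the \emph{collective variable}
\begin{equation}
X(f)=\ell^{-\frac12}\int f(x/\ell)\,\nu(dx).
\end{equation}

\begin{thm}\label{thm:plasmon}
Allow also $M=1$. Let $\Psi$ be any normalized ground state of $H_N$ and let $K=H_N-\inf\sigma(H_N)$. For every real $f\in C_c^\infty(\R^3)$ and every bounded continuous function $G$,
\[
\lim_{\ell\to\infty}2\big\langle X(f)\Psi,K\,G(K)X(f)\Psi\big\rangle=\big\langle\nabla f,G(\sqrt T)\nabla f\big\rangle_{\mathfrak h}.
\]
\end{thm}

We comment on these results.

\medskip
\textbf{1.} If $\omega\neq0$, the equation $T\xi=\omega^2\xi$ says that $\xi=\nabla g$ on the bodies, where
\[
\dv\big(\varepsilon(x,\omega)\nabla g\big)=0,\qquad\varepsilon(x,\omega)=1-\frac{4\pi b(x)}{\omega^2}.
\]
This is electrostatics with the Drude dielectric function. For matrices, the integral defining $\Er$ equals $\frac12\tr(\sqrt T-\sqrt{T_0})$. So $\Er$ is the Lifshitz energy in the form given in \cite{KNS}. The function $F$ is the one in the bosonic term of \cite[Theorem 1.1]{CHN2}. No exchange term appears, since the bodies do not overlap. The operator $W$ is not small and enters to all orders.

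\medskip
\textbf{2.} For a homogeneous ball put $\omega_p=\sqrt{4\pi\rho}$. If $f$ agrees on the ball with a homogeneous harmonic polynomial of degree $l\ge1$, then $T\nabla f=\omega_p^2\frac l{2l+1}\nabla f$. By Theorem \ref{thm:plasmon}, the entire oscillator strength of $f$ then concentrates at the frequency $\omega_p\sqrt{l/(2l+1)}$. For $l=1$ this is the Mie resonance $\omega_p/\sqrt3$, and as $l\to\infty$ it tends to Ritchie's frequency $\omega_p/\sqrt2$. For two such balls of radius $a$ with centers at distance $D\gg a$, the dipole modes give $\Er\approx-\frac{\sqrt3}4\omega_p(a/D)^6$.

\medskip
\textbf{3.} We compare with $\Es$ and not with the sum of the energies of the isolated bodies. Their difference is the static interaction, which we do not compute. One does not expect it to be small in general: a surface dipole layer that varies along the surface should produce a term of order $\ell$, the patch effect known from force measurements \cite{ST}. For two neutral balls we obtain a one-sided comparison with the isolated bodies, see \eqref{eq:balls}.

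\medskip
\textbf{4.} Theorem \ref{thm:main} shows that $\Es$ depends on the sets $\Lambda_\alpha$ only up to $o(1)$. We give no rate of convergence, and we do not treat positive temperature, retardation or a lattice of point nuclei.

\subsection{Overview of the Proof}

\subsubsection*{Separating the Bodies}

Let $\Lambda=\bigcup_\alpha\Lambda_\alpha$. For $\bN=(N_1,\dots,N_M)$, let $\cH_\bN$ be the space of antisymmetric wave functions with exactly $N_\alpha$ electrons in $\ell\Lambda_\alpha$ and none elsewhere. It is the tensor product of the spaces of the individual bodies. We write $H$ for the Hamiltonian on $\cH_\bN$ with Dirichlet boundary conditions; its domain is $H^2\cap H^1_0$. Let $E(\bN)$ be its ground state energy and $\Es(\bN)$ the lowest energy of a product state. We call $\bN$ \emph{nearly neutral} if $|N_\alpha-Z_\alpha|\le C_1\ell^2$ for all $\alpha$, with $C_1$ arbitrary but fixed. Most of the paper is devoted to the following version of Theorem \ref{thm:main}.

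\begin{thm}\label{thm:sector}
$E(\bN)-\Es(\bN)\to\Er$ as $\ell\to\infty$, uniformly over nearly neutral $\bN$.
\end{thm}

For example, take two neutral balls in concentric spherical containers, with ground state energies $E_1,E_2$. By Newton's theorem their rotation averaged ground states do not interact. Hence $\Es(\bN)\le E_1+E_2$, and
\begin{equation}\label{eq:balls}
E(\bN)\le E_1+E_2+\Er+o(1).
\end{equation}
This is a macroscopic analogue of the attraction bound of Lieb and Thirring \cite{LT}.

On $\cH_\bN$ the bodies interact only through collective variables. Let $H_\alpha$ be the Hamiltonian of body $\alpha$ alone.

\begin{lem}\label{lem:kernel}
There are real functions $\phi_a,\psi_a\in C_c^\infty(\R^3)$, $a\in\mathbb N$, independent of $\ell$ and supported in a fixed ball, with $\sum_a(\|\phi_a\|_{C^2}+\|\psi_a\|_{C^2})<\infty$, such that
\[
H=\sum_\alpha H_\alpha+\sum_aX(\phi_a)X(\psi_a),\qquad W=\sum_a\big(|\nabla\phi_a\rangle\langle\nabla\psi_a|+|\nabla\psi_a\rangle\langle\nabla\phi_a|\big).
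\]
For each $a$ there are $\alpha\ne\alpha'$ such that $\phi_a=0$ on $\Lambda\setminus\Lambda_\alpha$ and $\psi_a=0$ on $\Lambda\setminus\Lambda_{\alpha'}$.
\end{lem}

\pf Choose $\chi_\alpha\in C_c^\infty$ with disjoint supports and $\chi_\alpha=1$ on $\Lambda_\alpha$. For $\alpha<\alpha'$, expand the smooth function $\chi_\alpha(x)\chi_{\alpha'}(y)/|x-y|$ on a large cube in a real Fourier series $\sum c_{kk'}e_k(x)e_{k'}(y)$. The coefficients decay faster than any power. Take the pairs $|c_{kk'}|^{1/2}\chi_\alpha e_k$ and $\mathrm{sgn}(c_{kk'})|c_{kk'}|^{1/2}\chi_{\alpha'}e_{k'}$, and use $v(x)=\ell^{-1}v(x/\ell)$. \eop

\subsubsection*{The Variance Penalty}

The RPA replaces $X(f)$ by $\langle\nabla f,Q\rangle$, where $Q$ is the coordinate of an oscillator with potential $\frac12\langle Q,TQ\rangle$. It thus predicts that $\Var X(f)\approx\frac12\langle\nabla f,T^{-1/2}\nabla f\rangle$. This would follow from Theorem \ref{thm:plasmon} with $G(\omega)=1/\omega$, but the singularity at $\omega=0$ cannot be controlled for the true ground state.

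We therefore minimize the nonlinear functional
\begin{equation}\label{eq:pen-intro}
\langle\Psi,H\Psi\rangle+\frac s2\sum_a\Var_\Psi X(f_a),\qquad0<s\le1 .
\end{equation}
A minimizer is a ground state of a Hamiltonian to which Theorem \ref{thm:plasmon} extends. In addition, the second variation bounds its static susceptibility by $1/s$. This bound makes $G(\omega)=1/\omega$ admissible, and it gives $\Var X(f_a)\le Cs^{-1/2}$, which is integrable at $s=0$. Hence we can compute how the minimum depends on $s$, all the way down to the true ground state energy. For $f_a=\phi_a-\psi_a$ and $s=1$, the penalty cancels the correlated part of the interaction between the bodies, and the minimum is attained on product states. We then switch off the remaining penalty within the class of product states and arrive at $\Es(\bN)$.

Integration over a coupling constant is the usual route to the RPA in density functional theory \cite{LP}. Linearizing a negative square by minimizing over a parameter is the idea of the approximating Hamiltonian method \cite{Bog}.

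\subsubsection*{Outline of the Paper}

Section \ref{sec:apriori} contains a priori bounds on the ground state. They rest on a quantum version of the classical argument in which one charge is moved and its new position is averaged; this goes back to Lieb and was developed by Lebl\'e and Thoma, see \cite{Tho}. In Section \ref{sec:plasma} we prove an approximate equation of motion for the collective variables and deduce Theorem \ref{thm:plasmon}. The commutator used there is the one behind the third moment sum rule \cite{Puff}, and its potential part also occurs in the transport method for classical Coulomb gases \cite{LS}. In Section \ref{sec:corr} we analyze \eqref{eq:pen-intro} and prove Theorem \ref{thm:sector}. In Section \ref{sec:walls} we remove the walls and conclude Theorem \ref{thm:main}. Two standard energy bounds are recalled in Appendix \ref{app}.

Throughout, $\ell$ is large, $\epsilon>0$ is arbitrary, and constants do not depend on $\ell$, on the nearly neutral sector or on the choice of ground state. We write $\langle\,\cdot\,\rangle$ for the expectation in the state $\Psi$ under consideration. All limits hold along arbitrary sequences of admissible data, and hence uniformly.

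\section{A Priori Estimates}\label{sec:apriori}

We need a slightly larger class of Hamiltonians. Let $M\ge1$, let $\bN$ be nearly neutral, write $N=|\bN|$, and put
\begin{equation}\label{eq:Hsharp}
H^\sharp=H+\cP=\Hk+\cV,\qquad\cP=\frac12\sum_aX(f_a)^2+X(\lambda).
\end{equation}
The real functions $f_a$ and $\lambda$ are supported in a fixed ball. The $f_a$ do not depend on $\ell$, while $\lambda$ may, and
\begin{equation}\label{eq:class}
\sum_a\|f_a\|_{C^2}<\infty,\qquad\|\lambda\|_{C^2}\le C\ell^{3/2}.
\end{equation}
In this section and the next we also allow the case without walls: $\Lambda=\R^3$, all of $b$ counts as one body, and $\cP=0$. Let $\Psi$ be a normalized ground state of $H^\sharp$ with energy $E^\sharp$, and let $K=H^\sharp-E^\sharp$. For every bounded real Lipschitz function $O$ of the positions, symmetric or not, the eigenvalue equation gives
\begin{equation}\label{eq:IMS}
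\langle O\Psi,KO\Psi\rangle=\tfrac12\big\langle|\nabla O|^2\big\rangle,\qquad|\nabla O|^2=\sum_j|\nabla_jO|^2 .
\end{equation}

Fix a radial probability density $\eta$ such that $\sqrt\eta$ is smooth and is positive exactly on the open unit ball, and put $\eta_R=R^{-3}\eta(\cdot/R)$. Fix a radial $\theta\in C_c^\infty(B(0,2))$ with $0\le\theta\le1$ and $\theta=1$ on $B(0,1)$. The smeared field and its energy are
\[
\cE=\nabla(v*\eta*\nu),\qquad\cD=\ell^3+\int_{\R^3}|\cE|^2\le C\ell^6 .
\]
Since $-\dv\cE=4\pi\,\eta*\nu$, every Lipschitz function $\varphi$ vanishing at infinity obeys
\begin{equation}\label{eq:linear}
\Big|\int\varphi\,d\nu\Big|\le C\|\nabla\varphi\|_2\,\cD^{1/2}+C\ell^3\|\nabla\varphi\|_\infty .
\end{equation}
For $f$ supported in a fixed ball we thus have
\begin{equation}\label{eq:X}
|X(f)|\le C\|f\|_{C^1}\min\{\cD^{1/2},\ell^{5/2}\},\qquad|\nabla X(f)|\le C\|\nabla f\|_\infty ,
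\end{equation}
and consequently
\begin{equation}\label{eq:P}
|\nabla_j\cP|\le C\min\{\ell^{-3/2}\cD^{1/2},\ell\},\qquad|\nabla_i\nabla_j\cP|\le C(\delta_{ij}+\ell^{-3}).
\end{equation}

Given a compact set $\Sigma\subset\Lambda$, put
\[
\cZ=\mathbb Z^3\cap\ell\Sigma,\qquad n_*=1+\max_{z\in\cZ}\mu(B(z,10)),\qquad\Psi_{z,j}=\theta(x_j-z)\Psi .
\]
We denote by $Y_j$ the positions and spins of all electrons other than the $j$-th. We write $\mu_j$ and $n_j$ for $\mu$ and $n_*$ computed from these electrons only.

\begin{thm}\label{thm:apriori}
For all $p\ge1$ and $\epsilon>0$,
\begin{align}
\Hk+\cD&\le C(K+\ell^3),\label{eq:ap1}\\
\langle n_*^p\,\cD\rangle&\le C\ell^{3+\epsilon},\label{eq:ap2}\\
\sum_{z\in\cZ}\sum_j\int\Big(\|\Psi_{z,j}\|_{H^2}^2+n_j^p\|\Psi_{z,j}\|_\infty^2\Big)dY_j&\le C\ell^{3+\epsilon},\label{eq:ap3}
\end{align}
where the norms in \eqref{eq:ap3} are taken in the variable $x_j$.
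\end{thm}

Inequality \eqref{eq:ap1} follows from Lemma \ref{lem:energy}, because \eqref{eq:X} gives $-C\ell^{3/2}\cD^{1/2}\le\cP\le C\cD$. The rest of the section proves the other two bounds.

\subsubsection*{Inserting Electrons}

To move an electron without violating the exclusion principle, we place it in an empty ball whose radius depends on the configuration.

\begin{lem}\label{lem:insert}
Let $\Phi$ be a normalized antisymmetric $H^1$ function of $n$ electrons, let $y_1,\dots,y_m$ be distinct points, and let $R>0$. Let $\mathcal U$ be one of the potentials $V,\cV$ for $n+m$ electrons, and suppose that $\Delta_j\mathcal U\le\beta$ for $x_j\in\bigcup_kB(y_k,R)$, where $\beta\ge0$. Put
\[
d_k=\min\Big\{R,\ \min_{j\le n}|y_k-x_j|,\ \min_{k'\ne k}|y_k-y_{k'}|\Big\}.
\]
There is a mixed state of $n+m$ electrons, supported on configurations from $\supp\Phi$ with one electron added in each $B(y_k,R)$, in which the expectation of $\Hk+\mathcal U$ is at most
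\[
\Big\langle\Phi,\Big(\Hk+\mathcal U(\,\cdot\,,y_1,\dots,y_m)+C\sum_kd_k^{-2}\Big)\Phi\Big\rangle+Cm\beta R^2 .
\]
\end{lem}

\pf Take a real $\zeta\in C_c^\infty((2,4))$ with $\int\zeta(r)^2dr/r=1$. For $r\in(0,\infty)^m$ put $L_r=\prod_k\zeta(d_k/r_k)$, and let $d\pi=\prod_kdr_k/r_k$. The functions $L_r$ are symmetric in $x_1,\dots,x_n$, and
\[
\int L_r^2\,d\pi=1,\qquad\int|\nabla L_r|^2d\pi\le C\sum_kd_k^{-2}.
\]
In the second relation we used $|\nabla d_k|\le1$; the cross terms vanish because each factor of $L_r$ is normalized separately.

Let $u_k=\sqrt{\eta_{r_k}(\cdot-y_k)}$, with a fixed spin. Where $L_r\neq0$ we have $d_k/4<r_k<d_k/2$, so the balls $B(y_k,r_k)$ are disjoint and contain none of the $x_j$. The different terms of the wedge product $(L_r\Phi)\wedge u_1\wedge\dots\wedge u_m$ therefore have disjoint supports, and its norm and energy are those of the tensor product. The kinetic energy of $u_k$ is $Cr_k^{-2}\le Cd_k^{-2}$. By the mean value inequality, averaging $\mathcal U$ against $|u_k|^2$ gives at most its value at $y_k$ plus $C\beta R^2$. Integrating the projections onto these wedge products against $d\pi$ and applying the IMS localization formula gives the claim. \eop

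For $0<\gamma\le1$ and $m=1$ we have $d_1^{-2}\le(\gamma R)^{-2}+\sum_j|y_1-x_j|^{-2}1(|y_1-x_j|<\gamma R)$. We apply the lemma to the electrons other than the $j$-th, and average $y_1$ with the density $\eta_R(\cdot-x)$. Suppose that $B(x,2R)\subset\ell\Lambda_\alpha$, and that on this ball $\beta$ bounds the Laplacian in $x_j$ of $\cP-(v*b_\ell)(x_j)$. The variational principle then yields
\begin{equation}\label{eq:insert}
\frac12\sum_{i\ne j}p_i^2+\overline\cV_R(x,Y_j)+\frac C{R^2}\Big(\gamma^{-2}+\gamma\,\mu_j(B(x,2R))\Big)+C\beta R^2\ge E^\sharp ,
\end{equation}
where $\overline\cV_R(x,Y_j)=\int\eta_R(y-x)\cV(y,Y_j)dy$. This holds on antisymmetric functions of $Y_j$ in the sector with one electron less in body $\alpha$. By \eqref{eq:P}, a constant $\beta$ is always admissible. If $\cP=0$ and the ball does not meet $\supp b_\ell$, then $\beta=0$ is admissible.

\subsubsection*{Estimation of the Local Particle Number}

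\begin{prop}\label{prop:number}
Let $R\ge1$ and $B(z,R\log^2\ell)\subset\ell\Lambda$. Suppose that some $\beta\le CR^{-3}$ is admissible on this ball. Then $\langle\mu(B(z,R))^p\rangle\le C_p$ for every $p\ge1$. Here near neutrality may be replaced by $N\le C\ell^3$.
\end{prop}

\pf By Newton's theorem $v-v*\eta_R$ is nonnegative, and it is at least $c/R$ on $B(0,R/2)$. Hence
\[
\cV(x,Y_j)-\overline\cV_R(x,Y_j)\ge\frac cR\,\mu_j(B(x,R/2))-C\beta R^2 .
\]
We use \eqref{eq:insert} with $x=x_j$ and drop $p_j^2$. On functions that are antisymmetric in $Y_j$ and supported where $x_j\in B(z,2R)$, this gives
\[
RK\ge c\,\mu_j(B(x_j,R/2))-C\gamma\,\mu_j(B(x_j,2R))-C_\gamma .
\]

We may assume $p\ge3$. Put $n=\mu(B(z,R))$, $\tilde n=1+\mu(B(z,4R))$ and $\theta_j=\theta((x_j-z)/R)$. We apply the last inequality to $O_j\Psi$, where $O_j=\theta_j(1+\sum_i\theta_i)^{(p-2)/2}$, and sum over $j$. On the left we use \eqref{eq:IMS} and $\sum_j|\nabla O_j|^2\le C_pR^{-2}\tilde n^{p-1}$. On the right we partition $B(z,R)$ into a bounded number of sets of diameter less than $R/2$, which shows that $\sum_j\theta_j^2\mu_j(B(x_j,R/2))\ge cn^2-n$. Thus
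\[
\langle n^p\rangle\le C\gamma\langle\tilde n^p\rangle+C_{p,\gamma}\langle\tilde n^{p-1}\rangle\le2C\gamma\langle\tilde n^p\rangle+C'_{p,\gamma}.
\]
Cover $B(z,4R)$ by a bounded number of balls of radius $R$, and choose $\gamma$ small depending on $p$. The function $m(z)=\langle\mu(B(z,R))^p\rangle$ then satisfies
\[
m(z)\le\frac12\sup_{|z'-z|\le4R}m(z')+C_p .
\]
We can iterate this at least $\frac15\log^2\ell$ times inside $B(z,R\log^2\ell)$. Since $m\le N^p\le C\ell^{3p}$, the claim follows. \eop

With $R=1$ we get $\langle n_*^p\rangle\le C_p\ell^3$ for all $p$. So for every $\epsilon>0$ the probability of $n_*>\ell^\epsilon$ decays faster than any power of $\ell$. Since $\langle\cD\rangle\le C\ell^3$ and $n_*^p\cD\le C\ell^{3p+6}$, this proves \eqref{eq:ap2}.

\subsubsection*{Estimation of the Second Derivatives}

Fix $z\in\cZ$ and $j$. By \eqref{eq:insert} with $x=z$ and $R=\gamma=1$, the operator
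\[
K'=\frac12\sum_{i\ne j}p_i^2+\overline\cV_1(z,Y_j)+Cn_j-E^\sharp
\]
is nonnegative. It commutes with $p_j^2$, and $K\Psi=0$. Therefore
\begin{equation}\label{eq:H2}
\tfrac12\|p_j^2\Psi_{z,j}\|\le\big\|(\tfrac12p_j^2+K')\Psi_{z,j}\big\|\le\tfrac12\big\|[p_j^2,\theta(x_j-z)]\Psi\big\|+\big\|\big(\cV-\overline\cV_1(z,Y_j)-Cn_j\big)\Psi_{z,j}\big\| .
\end{equation}

The potential generated by the part of $\nu$ outside $B(z,6)$ is harmonic in that ball. On $B(z,5)$ it is unchanged by smearing with $\eta$, so there its gradient differs from $\cE$ by at most $Cn_*$. By the mean value property, this gradient is bounded on $B(z,2)$ by $C(\|\cE\|_{L^2(B(z,5))}+n_*)$. Together with \eqref{eq:P}, we obtain for $x_j\in B(z,2)$
\[
\big|\cV-\overline\cV_1(z,Y_j)\big|\le\sum_{i\ne j,\ x_i\in B(z,6)}\frac1{|x_j-x_i|}+Cn_*+Ce_z,
\]
where $e_z=\|\cE\|_{L^2(B(z,5))}+\ell^{-3/2}\cD^{1/2}$. Note that $\sum_{z\in\cZ}e_z^2\le C\cD$.

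For fixed $Y_j$, Hardy's inequality bounds the contribution of the singular sum by
\[
2n_j\|\nabla_j\Psi_{z,j}\|_2\le\tfrac14\|p_j^2\Psi_{z,j}\|_2+4n_j^2\|\Psi_{z,j}\|_2 .
\]
The first term is absorbed on the left of \eqref{eq:H2}. Squaring and summing, we find by \eqref{eq:ap1} and \eqref{eq:ap2}
\[
\sum_{z,j}\|p_j^2\Psi_{z,j}\|^2\le C\big\langle\Hk+Nn_*^4+n_*\cD\big\rangle\le C\ell^{3+\epsilon}.
\]
Finally, the inequality $\|u\|_\infty^2\le C\|u\|_2^{1/2}\|\Delta u\|_2^{3/2}$ on $\R^3$ gives $n_j^p\|u\|_\infty^2\le C\|\Delta u\|_2^2+Cn_j^{4p}\|u\|_2^2$. This proves \eqref{eq:ap3} and completes the proof of Theorem \ref{thm:apriori}. \eop

\section{Analysis of the Plasma Oscillations}\label{sec:plasma}

We keep the setting of Section \ref{sec:apriori}. The plasmon operator belonging to $H^\sharp$ is
\[
T^\sharp=T+\sum_a|\nabla f_a\rangle\langle\nabla f_a| .
\]
Let $\mathcal F$ be the space of bounded continuous real functions $f$ with $\nabla f\in L^5(\R^3)$. For $f\in\mathcal F$, the potential $|\nabla f|^2$ is form bounded with respect to the Laplacian, so \eqref{eq:IMS} extends to $O=X(f)$. We put
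\[
U(f)=\sqrt{2K}\,X(f)\Psi .
\]

\begin{thm}\label{thm:spectral}
For every $f\in\mathcal F$ and every bounded continuous $G$,
\[
\langle U(f),G(K)U(f)\rangle\to\big\langle\nabla f,G(\sqrt{T^\sharp})\nabla f\big\rangle_{\mathfrak h}.
\]
\end{thm}

The case without walls is Theorem \ref{thm:plasmon}. For real $f\in C_c^\infty(\Lambda)$ define
\begin{equation}\label{eq:g}
g=g_0+\sum_a\langle\nabla f_a,\nabla f\rangle_{\mathfrak h}f_a,\qquad g_0=-\dv\big(v*(b\nabla f)\big).
\end{equation}
Then $\nabla g=T^\sharp\nabla f$ in $\mathfrak h$, and $g\in\mathcal F$ by the Calder\'on--Zygmund inequality. The main work is to prove the following equation of motion.

\begin{prop}\label{prop:motion}
For $f$ and $g$ as in \eqref{eq:g},
\[
\big\|K^{1/2}(1+K)^{-1}\big(K^2X(f)-X(g)\big)\Psi\big\|\le C\ell^{-\frac1{10}+\epsilon}.
\]
\end{prop}

\subsection{The Equation of Motion}

Put $f_\ell=f(\cdot/\ell)$, $\xi=\nabla f_\ell$ and $S=\nabla^2f_\ell$, so that $|\nabla^mf_\ell|\le C\ell^{-m}$. We use Theorem \ref{thm:apriori} with a compact neighborhood $\Sigma\subset\Lambda$ of $\supp f$. Commuting twice with $H^\sharp$ gives
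\begin{equation}\label{eq:double}
\ell^{1/2}K^2X(f)\Psi=\sum_j\Big(\xi(x_j)\cdot\nabla_j\cV-p_j\cdot S(x_j)p_j+\tfrac14\Delta^2f_\ell(x_j)\Big)\Psi .
\end{equation}
This identity holds at first in the sense of distributions. By \eqref{eq:force} below, the potential on the right has only Coulomb singularities, so the right side is in $L^2$. Since $KX(f)\Psi\in H_0^1$, it follows that $X(f)\Psi$ is in the domain of $K^2$.

Introduce the symmetric kernel $k(x,y)=(\xi(x)-\xi(y))\cdot\nabla v(x-y)$. It vanishes unless $x$ or $y$ lies in $\supp f_\ell$, and
\begin{equation}\label{eq:k}
|k|\le\frac{C\ell^{-2}}{|x-y|},\qquad|\nabla_xk|\le\frac{C\ell^{-2}}{|x-y|^2},\qquad|\nabla_y\nabla_xk|\le\frac{C\ell^{-2}}{|x-y|^3}.
\end{equation}
Since $\int k(x,y)b_\ell(y)dy=\xi(x)\cdot\nabla(v*b_\ell)(x)+g_0(x/\ell)$, we have
\begin{equation}\label{eq:force}
\sum_j\xi(x_j)\cdot\nabla_jV=\sum_jg_0(x_j/\ell)+\cR_V,\qquad\cR_V=\sum_{i<j}k(x_i,x_j)-\sum_j\int k(x_j,y)b_\ell(y)dy .
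\end{equation}
For the contribution of $\cP$ we use
\[
\sum_j\xi(x_j)\cdot\nabla_jX(h)=\ell^{1/2}\langle\nabla f,\nabla h\rangle_{\mathfrak h}+\ell^{-2}X(\nabla f\cdot\nabla h).
\]
Altogether
\begin{equation}\label{eq:motion}
\ell^{1/2}\big(K^2X(f)-X(g)\big)\Psi=(\mathrm{const}+\cR_0+\cR_V-\cR_{\mathrm{kin}})\Psi ,
\end{equation}
where $\cR_{\mathrm{kin}}=\sum_jp_j\cdot S(x_j)p_j$ and
\[
\cR_0=\ell^{-2}\Big(\sum_aX(f_a)X(\nabla f\cdot\nabla f_a)+X(\nabla f\cdot\nabla\lambda)\Big)+\frac14\sum_j\Delta^2f_\ell(x_j).
\]

We measure these operators in the seminorm $\sn O=\|K^{1/2}(1+K)^{-1}O\Psi\|$, which vanishes on constants. We must show that each of them is $O(\ell^{2/5+\epsilon})$. Their natural size is $\ell$, so the vanishing of the weight $K^{1/2}$ at zero is essential. We have two bounds at our disposal:
\begin{equation}\label{eq:two}
\sn O^2\le\langle O\Psi,KO\Psi\rangle,\qquad\sn O\le\sup\big\{|\langle\Phi,O\Psi\rangle|\ \big|\ \langle\Phi,(1+K)\Phi\rangle\le1\big\}.
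\end{equation}
We use the first for regular terms and the second for singular terms. By \eqref{eq:ap1}, the vectors $\Phi$ in the supremum, extended by zero, satisfy
\begin{equation}\label{eq:test}
\sum_j\int\|\Phi\|^2_{H^1(\R^3,dx_j)}\,dY_j\le C\ell^3 .
\end{equation}
By \eqref{eq:X} we have $|\nabla\cR_0|^2\le C\ell^{-4}\cD$, and so $\sn{\cR_0}^2\le C\ell^{-1}$ by \eqref{eq:IMS}.

\subsubsection*{Estimation of the Potential Term}

\begin{lem}\label{lem:pot}
$\sn{\cR_V}\le C\ell^{2/5+\epsilon}$.
\end{lem}

\pf Let $\delta=\ell^{-2/5}$ and $k_<(x,y)=\theta((x-y)/\delta)k(x,y)$. Put $\cR_<=\sum_{i<j}k_<(x_i,x_j)$ and $\cR_>=\cR_V-\cR_<$.

By \eqref{eq:k}, $\|k_<(\cdot,y)\|_{6/5}\le C\ell^{-2}\delta^{3/2}$. We apply the H\"older and Sobolev inequalities in $x_j$ on each ball $B(z,1)$, $z\in\cZ$. At most $n_j$ indices $i$ contribute on such a ball. Hence, by \eqref{eq:test} and \eqref{eq:ap3},
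\[
|\langle\Phi,\cR_<\Psi\rangle|\le C\ell^{-2}\delta^{3/2}\sum_{z,j}\int n_j\|\Phi\|_{H^1(B(z,1))}\|\Psi_{z,j}\|_\infty\,dY_j\le C\delta^{3/2}\ell^{1+\epsilon}=C\ell^{2/5+\epsilon}.
\]

The function $\cR_>$ is Lipschitz, and
\[
\nabla_j\cR_>=\int\nabla_x(k-k_<)(x_j,y)\,\mu(dy)-\int\nabla_xk(x_j,y)\,b_\ell(y)dy .
\]
Let $r=\ell^{4/5}$, and split both integrals with the cutoff $\theta((x_j-y)/r)$. The inner parts vanish unless $x_j$ is within $2r$ of $\supp f_\ell$. By \eqref{eq:k} they are bounded by
\[
C\ell^{-2}n_*(\delta^{-2}+r)\le C\ell^{-6/5}n_* .
\]
The outer parts combine to $\int\varphi\,d\nu$, where $|\nabla\varphi(y)|\le C\ell^{-2}|x_j-y|^{-3}1(|x_j-y|\ge r)$. By \eqref{eq:linear} this is at most
\[
C\ell^{-2}\big(r^{-3/2}\cD^{1/2}+\ell^3r^{-3}\big)\le C\ell^{-6/5}(\cD/\ell^3)^{1/2}.
\]
Thus $|\nabla\cR_>|^2\le C\ell^{-12/5}n_*^2\cD$. Now \eqref{eq:IMS} and \eqref{eq:ap2} give $\sn{\cR_>}^2\le C\ell^{3/5+\epsilon}$. \eop

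\subsubsection*{Estimation of the Kinetic Term}

Because of the Coulomb cusp, $\cR_{\mathrm{kin}}\Psi$ need not have finite energy. We therefore replace derivatives by finite differences.

\begin{lem}\label{lem:kin}
$\sn{\cR_{\mathrm{kin}}}\le C\ell^{2/5+\epsilon}$.
\end{lem}

\pf In this proof let $\delta=\ell^{-3/5}$. Let $\tilde p$ be the vector obtained by applying $\delta^{-1}\sin(\delta\,\cdot)$ to each component of $p$. Define the one-body operator $a=\tilde p\cdot S\tilde p$, and put $A=\sum_ja_j$.

\emph{The difference $\cR_{\mathrm{kin}}-A$.} Since $|t-\sin t|\le t^2$, the operator $p-\tilde p$ has norm at most $C\delta$ from $H^m$ to $H^{m-2}$. Hence
\[
p\cdot Sp-a=p\cdot S(p-\tilde p)+(p-\tilde p)\cdot S\tilde p
\]
has norm at most $C\ell^{-2}\delta$ from $H^2$ to $H^{-1}$. It only involves the values of a function within distance $1$ of $\supp f_\ell$, so we may multiply $\Psi$ by a smooth cutoff in $x_j$ and use \eqref{eq:ap3}. With \eqref{eq:test} we obtain $\sn{\cR_{\mathrm{kin}}-A}\le C\delta\ell^{1+\epsilon}=C\ell^{2/5+\epsilon}$.

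The operator $A$ is bounded and self-adjoint, and it preserves the domain of $H^\sharp$. By \eqref{eq:two},
\[
\sn A^2\le-\tfrac12\big\langle[A,[A,H^\sharp]]\big\rangle .
\]
It remains to show that the right side is $O(\ell^{4/5+\epsilon})$.

\emph{The kinetic energy.} We have $\|a\|\le C\ell^{-2}\delta^{-2}$ and $\|[a,p]\|\le C\ell^{-3}\delta^{-2}$. Expanding $[a,p^2]=p\cdot[a,p]+[a,p]\cdot p$ gives
\[
\big|\langle[A,[A,\Hk]]\rangle\big|\le C\ell^{-5}\delta^{-4}\langle\Hk+N\rangle\le C\ell^{2/5}.
\]

\emph{A formula for potentials.} The operator $a$ is a sum of a bounded number of terms $c_w(x)\tau_w$. Here $\tau_w$ is the translation by a vector $|w|\le2\delta$, the function $c_w$ is supported within $\delta$ of $\supp f_\ell$, and
\[
|c_w|\le C\ell^{-2}\delta^{-2},\qquad|\nabla c_w|\le C\ell^{-3}\delta^{-2}.
\]
For a multiplication operator $\mathcal U$ we have
\begin{equation}\label{eq:shift}
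[A,[A,\mathcal U]]=\sum_{j,w}\sum_{i,w'}c_w(x_j)\,c_{w'}(x_i+\delta_{ij}w)\,\big(\mathcal U^{ww'}-2\,\mathcal U^w+\mathcal U\big)\,\tau_{j,w}\tau_{i,w'},
\end{equation}
where the superscripts $w$ and $w'$ indicate the shifts $x_j\to x_j+w$ and $x_i\to x_i+w'$. We estimate each term by $|\langle\Psi,O\tau\Psi\rangle|\le\frac12\int|O|(|\Psi|^2+|\tau\Psi|^2)$. Split
\[
\cV=\cV_{\mathrm{SR}}+\cV_{\mathrm{LR}},\qquad\cV_{\mathrm{SR}}=\sum_{i<j}(\theta v)(x_i-x_j)-\sum_j\big((\theta v)*b_\ell\big)(x_j).
\]

\emph{The short-range part.} The function $(\theta v)*b_\ell$ is uniformly Lipschitz, so it contributes at most $C\ell^{-4}\delta^{-3}N\le C\ell^{4/5}$. For $\mathcal U=(\theta v)(x_i-x_j)$, only $a_i+a_j$ enters the double commutator. We have
\[
|(\theta v)(x+w)-(\theta v)(x)|\le C|w|\big(|x|^{-2}+|x+w|^{-2}\big).
\]
So this pair contributes at most $C\ell^{-4}\delta^{-3}$ times a bounded number of expectations of the form
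\[
\big\langle|x_i-x_j+w''|^{-2}\,1(|x_i-x_j|\le4)\,1(\dist(x_j,\supp f_\ell)\le5)\big\rangle,\qquad|w''|\le1 .
\]
The singularity is integrable in $x_j$, uniformly in $x_i$ and $w''$. By \eqref{eq:ap3}, the sum over all pairs is therefore at most
\[
C\ell^{-4}\delta^{-3}\sum_{z,j}\int n_j\|\Psi_{z,j}\|_\infty^2\,dY_j\le C\ell^{4/5+\epsilon}.
\]

\emph{The long-range part.} Put $r_{ij}=1+|x_i-x_j|$. From \eqref{eq:P} and the smoothness of $(1-\theta)v$ we get
\begin{gather*}
|\nabla_j\cV_{\mathrm{LR}}|\le C\sum_ir_{ij}^{-2}+C\ell,\qquad|\nabla_j^2\cV_{\mathrm{LR}}|\le C\sum_ir_{ij}^{-3}+C\log\ell,\\
|\nabla_i\nabla_j\cV_{\mathrm{LR}}|\le Cr_{ij}^{-3}+C\ell^{-3}\quad(i\ne j).
\end{gather*}
These majorants change only by bounded factors under the shifts. For $x_j$ within distance $1$ of $\supp f_\ell$ we have $\sum_ir_{ij}^{-2}\le Cn_*\ell$ and $\sum_ir_{ij}^{-3}\le Cn_*\log\ell$.

In \eqref{eq:shift} we replace $c_{w'}(x_i+\delta_{ij}w)$ by $c_{w'}(x_i)$. This affects only the terms $i=j$, and the total error is at most $C\ell^{-5}\delta^{-2}N\ell\langle n_*\rangle$. After the replacement we may symmetrize in $(j,w)$ and $(i,w')$. The bracket becomes $\mathcal U^{ww'}-\mathcal U^w-\mathcal U^{w'}+\mathcal U$, which is bounded by $C\delta^2$ times the majorant of $\nabla_i\nabla_j\cV_{\mathrm{LR}}$. Hence
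\[
\big|\langle[A,[A,\cV_{\mathrm{LR}}]]\rangle\big|\le C\ell^{-4}\delta^{-2}N\langle n_*\rangle\log\ell\le C\ell^{1/5+\epsilon}.
\]
This completes the proof. \eop

Proposition \ref{prop:motion} follows from \eqref{eq:motion} and Lemmas \ref{lem:pot} and \ref{lem:kin}.

\subsection{Convergence of the Spectral Measures}

Let $\rho_\Psi$ be the one-body density of $\Psi$, and put $\rho_\ell(x)=\rho_\Psi(\ell x)$. The Lieb--Thirring inequality $\int\rho_\Psi^{5/3}\le C\langle\Hk\rangle$ (see \cite{LiSe}) and \eqref{eq:ap1} show that $\rho_\ell$ is bounded in $L^{5/3}$. For $h\in C_c^\infty(\R^3)$, \eqref{eq:X} gives $\int h(\rho_\ell-b)=\ell^{-5/2}\langle X(h)\rangle=O(\ell^{-1})$. Hence $\rho_\ell\rightharpoonup b$ weakly in $L^{5/3}$. By \eqref{eq:IMS} and polarization,
\begin{equation}\label{eq:isometry}
\mathrm{Re}\,\langle U(f),U(h)\rangle=\int\rho_\ell\,\nabla f\cdot\nabla h\to\langle\nabla f,\nabla h\rangle_{\mathfrak h},\qquad f,h\in\mathcal F .
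\end{equation}

Let $\mathfrak g\subset\mathfrak h$ be the closure of $\{\nabla f\mid f\in C_c^\infty(\Lambda)\}$. Since $b$ is bounded and compactly supported in $\Lambda$, this space contains $\nabla f$ for every $f\in\mathcal F$. By \eqref{eq:g} it is invariant under $T^\sharp$, and hence under $\mathsf R=(1+T^\sharp)^{-1}$. Put $\mathsf R_\ell=(1+K^2)^{-1}$.

Given $f\in\mathcal F$ and $\gamma>0$, choose $f'\in C_c^\infty(\Lambda)$ with $\|\nabla f'-\mathsf R\nabla f\|_{\mathfrak h}\le\gamma$, and define $g'$ from $f'$ by \eqref{eq:g}. Then $\|\nabla(f'+g'-f)\|_{\mathfrak h}\le C\gamma$. Proposition \ref{prop:motion} gives $\mathsf R_\ell U(f'+g')-U(f')\to0$. With \eqref{eq:isometry} we conclude that
\[
\limsup_{\ell\to\infty}\|\mathsf R_\ell U(f)-U(f')\|\le C\gamma .
\]
We repeat this $n$ times, use \eqref{eq:isometry} once more, and let $\gamma\to0$. The result is
\[
\langle U(f),\mathsf R_\ell^n\,U(f)\rangle\to\langle\nabla f,\mathsf R^n\nabla f\rangle_{\mathfrak h},\qquad n=0,1,2,\dots
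\]
So the spectral measures of $\mathsf R_\ell$ converge weakly on $[0,1]$. The limit is supported away from $0$ because $T^\sharp$ is bounded, and hence no mass escapes to $K=\infty$. This proves Theorem \ref{thm:spectral}. \eop

\section{Analysis of the Correlation Energy}\label{sec:corr}

We return to bounded containers. For $f_a$ and $\lambda$ as in \eqref{eq:class} and $0\le s\le1$, consider the functional
\begin{equation}\label{eq:functional}
\mathcal G_s(\Psi)=\langle\Psi,(H+X(\lambda))\Psi\rangle+\frac s2\sum_a\Var_\Psi X(f_a)
\end{equation}
on normalized vectors of $\cH_\bN$. Minimizers exist, since $H$ has compact resolvent and $\sum_a\|X(f_a)\|<\infty$ for fixed $\ell$. Put $P=\sum_a|\nabla f_a\rangle\langle\nabla f_a|$.

\begin{thm}\label{thm:variance}
Let $0<s\le1$ and let $\Psi$ be any minimizer of $\mathcal G_s$. Then, with $C$ independent of $s$ and $a$,
\begin{equation}\label{eq:varbound}
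\Var_\Psi X(f_a)\le Cs^{-1/2}\|\nabla f_a\|_\infty ,
\end{equation}
and for fixed $s$ and $a$,
\begin{equation}\label{eq:varlimit}
\lim_{\ell\to\infty}\Var_\Psi X(f_a)=\frac12\big\langle\nabla f_a,(T+sP)^{-1/2}\nabla f_a\big\rangle_{\mathfrak h}.
\end{equation}
\end{thm}

\pf Put $m_a=\langle X(f_a)\rangle$ and $\tilde X_a=X(f_a)-m_a$. Comparison with the trial state of Lemma \ref{lem:energy} gives $\mathcal G_s(\Psi)\le C\ell^3$. Hence $\langle\cD\rangle\le C\ell^3$, and $|m_a|\le C\ell^{3/2}\|f_a\|_{C^1}$ by \eqref{eq:X}. Up to a constant, the operator
\[
H^\sharp=H+X(\lambda)+\frac s2\sum_a\tilde X_a^2
\]
therefore belongs to the class \eqref{eq:Hsharp}, with the functions $\sqrt sf_a$ and $\lambda-s\sum_am_af_a$. Its plasmon operator is $T+sP$.

For every normalized $\Psi'$ we have
\[
\mathcal G_s(\Psi')=\langle\Psi',H^\sharp\Psi'\rangle-\frac s2\sum_a\langle\Psi',\tilde X_a\Psi'\rangle^2 .
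\]
Since $\mathcal G_s(\Psi')\ge\mathcal G_s(\Psi)=\langle H^\sharp\rangle$, the vector $\Psi$ is a ground state of $H^\sharp$. Moreover
\[
\langle\Psi',K\Psi'\rangle\ge\frac s2\langle\Psi',\tilde X_a\Psi'\rangle^2 .
\]
Take $\Psi'$ proportional to $\Psi+\gamma\Phi$, let $\gamma\to0$, and optimize the phase of $\Phi$. This gives
\[
2s\,|\langle\Phi,\tilde X_a\Psi\rangle|^2\le\langle\Phi,K\Phi\rangle
\]
for all $\Phi$ in the form domain. Thus $\tilde X_a\Psi$ is orthogonal to $\ker K$, and $2\langle\tilde X_a\Psi,K^{-1}\tilde X_a\Psi\rangle\le1/s$.

In terms of the spectral measure $\varsigma$ of $K$ in the vector $U(f_a)$, we have shown that
\[
\Var_\Psi X(f_a)=\frac12\int\frac{\varsigma(d\omega)}\omega,\qquad\int\frac{\varsigma(d\omega)}{\omega^2}\le\frac1s .
\]
The total mass of $\varsigma$ is at most $C\|\nabla f_a\|_\infty^2$, so \eqref{eq:varbound} follows from the Cauchy--Schwarz inequality. The frequencies $\omega\le\gamma$ contribute at most $\gamma/(2s)$ to the variance. The same holds for the weak limit of $\varsigma$, which inherits the bound on $\int\omega^{-2}$. We apply Theorem \ref{thm:spectral} with $G(\omega)=1/\max\{\omega,\gamma\}$ and let $\gamma\to0$ to obtain \eqref{eq:varlimit}. \eop

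\subsubsection*{Integration over the Coupling Constant}

Let $e(s)=\min\mathcal G_s$. For fixed $\ell$ this function is concave and Lipschitz on $[0,1]$. For any minimizer $\Psi_s$, the number $\frac12\sum_a\Var_{\Psi_s}X(f_a)$ is a supergradient of $e$ at $s$. Hence
\[
e(1)-e(0)=\frac12\int_0^1\sum_a\Var_{\Psi_s}X(f_a)\,ds .
\]
The bound \eqref{eq:varbound} is summable in $a$ and integrable in $s$. By dominated convergence,
\begin{equation}\label{eq:integrated}
e(1)-e(0)\to\mathcal I(T,P):=\frac14\int_0^1\sum_a\big\langle\nabla f_a,(T+sP)^{-1/2}\nabla f_a\big\rangle_{\mathfrak h}\,ds<\infty .
\end{equation}
We insert $x^{-1/2}=\frac2\pi\int_0^\infty(x+t^2)^{-1}dt$ and use
\[
\frac d{ds}\log\det\big(1+s(T+t^2)^{-1}P\big)=\tr\big((T+sP+t^2)^{-1}P\big).
\]
All integrands are nonnegative, so we may exchange the integrals and find
\begin{equation}\label{eq:det}
\mathcal I(T,P)=\frac1{2\pi}\int_0^\infty\log\det\big(1+(T+t^2)^{-1}P\big)\,dt .
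\end{equation}

\subsubsection*{Conclusion of Theorem \ref{thm:sector}}

With the functions of Lemma \ref{lem:kernel}, define
\begin{align*}
e(s)&=\min_\Psi\Big\{\langle\Psi,H\Psi\rangle+\frac s2\sum_a\Var_\Psi X(\phi_a-\psi_a)\Big\},\\
e_0(s)&=\min_{\Psi\text{ product}}\Big\{\langle\Psi,H\Psi\rangle+\frac s2\sum_a\big(\Var_\Psi X(\phi_a)+\Var_\Psi X(\psi_a)\big)\Big\}.
\end{align*}
Then $e(0)=E(\bN)$ and $e_0(0)=\Es(\bN)$. The corresponding operators on $\mathfrak h$ are
\[
P=\sum_a|\nabla(\phi_a-\psi_a)\rangle\langle\nabla(\phi_a-\psi_a)|,\qquad P_0=\sum_a\big(|\nabla\phi_a\rangle\langle\nabla\phi_a|+|\nabla\psi_a\rangle\langle\nabla\psi_a|\big).
\]
The operator $P_0$ is block diagonal, and $P=P_0-W$. Hence $T+P=T_0+P_0$.

\medskip
\emph{The first path.} By \eqref{eq:integrated}, $e(1)-e(0)\to\mathcal I(T,P)$.

\medskip
\emph{The second path.} Let $\Psi=\bigotimes_\alpha\Psi_\alpha$ be a minimizer for $e_0(s)$. Lemma \ref{lem:energy} again gives $\langle\cD\rangle\le C\ell^3$. If the other factors are kept fixed, $\Psi_\alpha$ minimizes a functional \eqref{eq:functional} for body $\alpha$ alone. Its functions $f_a$ are those $\phi_a$ and $\psi_a$ that belong to this body, and its external field is
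\[
\lambda=\sum_a\big(\langle X(\psi_a)\rangle\phi_a+\langle X(\phi_a)\rangle\psi_a\big).
\]
On $\Lambda_\alpha$ this field depends only on the other factors, and $\|\lambda\|_{C^2}\le C\ell^{3/2}$ by \eqref{eq:X}. So Theorem \ref{thm:variance} applies to each factor, with $T$ and $P$ replaced by the corresponding blocks of $T_0$ and $P_0$. The function $e_0$ is also a minimum of affine functions of $s$. The argument for \eqref{eq:integrated} thus gives $e_0(1)-e_0(0)\to\mathcal I(T_0,P_0)$.

\medskip
\emph{The paths meet.} By Lemma \ref{lem:kernel}, the functional defining $e(1)$ equals
\[
\sum_\alpha\langle H_\alpha\rangle+\sum_a\langle X(\phi_a)\rangle\langle X(\psi_a)\rangle+\frac12\sum_a\big(\Var X(\phi_a)+\Var X(\psi_a)\big).
\]
This expression depends only on the reduced density matrices of the $M$ bodies. On product states it agrees with the functional defining $e_0(1)$. It is concave in each density matrix separately, so we can replace these by pure states, one after the other, without increasing its value. Therefore $e(1)=e_0(1)$.

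\medskip
Combining the three statements, we obtain
\[
E(\bN)-\Es(\bN)\to\mathcal I(T_0,P_0)-\mathcal I(T,P).
\]
Since $T+P=T_0+P_0$, we have
\[
1+(T_0+t^2)^{-1}P_0=\big(1+(T_0+t^2)^{-1}W\big)\big(1+(T+t^2)^{-1}P\big).
\]
By \eqref{eq:det}, the limit is the absolutely convergent integral
\[
\frac1{2\pi}\int_0^\infty\log\det\big(1+(T_0+t^2)^{-1}W\big)\,dt .
\]
The diagonal blocks of $W$ vanish, so $\tr((T_0+t^2)^{-1}W)=0$ and this integral equals $\Er$. It is strictly negative, because $W\ne0$ and $F(x)<0$ for $x\neq0$. \eop

\section{Removal of the Walls}\label{sec:walls}

It remains to compare the Hamiltonian on $\R^3$ with the Hamiltonians in the containers.

\begin{thm}\label{thm:walls}
If $N\le C\ell^3$, then
\[
0\le\min_{|\bN|\le N}E(\bN)-\inf\sigma(H_N)\le C\ell^{-2}\log^{12}\ell .
\]
\end{thm}

We do not know that the work function is positive, so we cannot appeal to exponential decay in the vacuum. Instead we show that the vacuum contains few electrons. Since the potential is superharmonic there, these electrons can be swept into the containers or to infinity.

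\medskip
\pf By the HVZ theorem (see e.g. \cite{Lew}), $\inf\sigma(H_n)\le\inf\sigma(H_{n-1})$, and $H_n$ has a ground state if the inequality is strict. The first fact gives the lower bound. By the second we may decrease $N$, without changing $\inf\sigma(H_N)$, until $H_N$ has a ground state $\Psi$.

\emph{The number of electrons in the vacuum.} Let $D(x)=\dist(x,\supp b_\ell)$, and fix $d>0$ such that $\{D\le6d\ell\}\subset\ell\Lambda$. For $k\ge0$ let
\[
\mathcal N_k=\mu\big(\{2^kd\ell\le D\le2^{k+1}d\ell\}\big).
\]
This shell is covered by $C\log^6\ell$ balls with centers in the shell and radius $2^{k-1}d\ell/\log^2\ell$. Proposition \ref{prop:number} applies to each of them with $\beta=0$. Hence
\begin{equation}\label{eq:shell}
\langle\mathcal N_k^2\rangle\le C\log^{12}\ell\qquad\text{uniformly in }k .
\end{equation}

\emph{Localization.} Choose $\chi_{\mathrm{in}}^2+\chi_{\mathrm{out}}^2=1$ with gradients bounded by $C/\ell$, such that $\chi_{\mathrm{in}}=1$ on $\{D\le2d\ell\}$ and $\chi_{\mathrm{out}}=1$ on $\{D\ge3d\ell\}$. For $J\subset\{1,\dots,N\}$ put
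\[
\Psi_J=\prod_{j\in J}\chi_{\mathrm{out}}(x_j)\prod_{j\notin J}\chi_{\mathrm{in}}(x_j)\,\Psi .
\]
Then $\sum_J|\Psi_J|^2=|\Psi|^2$. We apply the IMS formula and drop the kinetic energy of the electrons in $J$:
\begin{equation}\label{eq:loc}
\inf\sigma(H_N)\ge\sum_J\Big\langle\Psi_J,\Big(\frac12\sum_{j\notin J}p_j^2+V\Big)\Psi_J\Big\rangle-C\ell^{-2}\langle\mathcal N_1\rangle .
\end{equation}
Now fix $J$ and the positions and spins of the electrons in $J$. As a function of the other variables, $\Psi_J$ is an antisymmetric function $\Phi$ with all electrons in $\{D\le3d\ell\}$.

\emph{Sweeping.} From each point $x_j$, $j\in J$, start an independent Brownian motion and stop it when it first meets $\{D\le4d\ell\}$. Discard the point if this never happens. Then displace each surviving point independently with the density $\eta_R$, where $R=d\ell/2$. This produces random points $y_1,\dots,y_m$ such that $B(y_k,R)\subset\{d\ell\le D\le5d\ell\}$.

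The interaction of one electron with all other charges is superharmonic outside $\supp b_\ell$, is bounded below, and tends to zero at infinity. Treating the points one at a time, we see that neither step increases the mean value of $V$.

We insert electrons at $y_1,\dots,y_m$ by Lemma \ref{lem:insert}, with $\beta=0$. The resulting state has at most $N$ electrons, all in $\ell\Lambda$. Its energy is therefore at least $E_{\min}=\min_{|\bN|\le N}E(\bN)$. Because of the random displacement, the mean of $d_k^{-2}$ given $m$ is at most $CR^{-2}(m+\mathcal N_0+\mathcal N_1+\mathcal N_2)$. Writing $\mathbb E$ for the average over the sweeping, we obtain
\[
E_{\min}\|\Phi\|^2\le\Big\langle\Phi,\Big(\frac12\sum_{j\notin J}p_j^2+V+C\ell^{-2}\,\mathbb E\big[m(m+\mathcal N_0+\mathcal N_1+\mathcal N_2)\big]\Big)\Phi\Big\rangle .
\]
A point $x$ survives with probability at most $C\ell/D(x)$. Hence $\mathbb E\,m^2\le C(1+\sum_k2^{-k}\mathcal N_k)^2$. We integrate over the fixed variables and sum over $J$. The theorem then follows from \eqref{eq:shell} and \eqref{eq:loc}. \eop

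\subsubsection*{Conclusion of Theorem \ref{thm:main}}

By definition $\Es=\min_{|\bN|\le N}\Es(\bN)$. Since $|N-Z|\le C_0\ell^2$, there is a nearly neutral sector with $|\bN|\le N$. By Lemma \ref{lem:energy},
\[
\min_{|\bN|\le N}E(\bN)\le\Es\le C\ell^3 .
\]
Conversely, let $|\bN|\le N$ and $E(\bN)\le C\ell^3$. The ground state of this sector has $\langle\cD\rangle\le C\ell^3$. With the cutoffs $\chi_\alpha$ from the proof of Lemma \ref{lem:kernel}, the bound \eqref{eq:X} gives
\[
|N_\alpha-Z_\alpha|=\ell^{1/2}|\langle X(\chi_\alpha)\rangle|\le C\ell^2 .
\]
So both minima may be restricted to nearly neutral sectors, for a suitable $C_1$. The convergence in Theorem \ref{thm:sector} is uniform over these sectors, and hence
\[
\min_{|\bN|\le N}E(\bN)=\Es+\Er+o(1).
\]
Theorem \ref{thm:walls} completes the proof. \eop

\appendix
\section{Basic Energy Bounds}\label{app}

\begin{lem}\label{lem:energy}
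If the number of electrons is at most $C\ell^3$, then $V\ge\frac1{8\pi}\cD-C\ell^3$ pointwise. Every nearly neutral sector contains a product state with $\langle H\rangle\le C\ell^3$, and hence with $\langle\Hk+\cD\rangle\le C\ell^3$.
\end{lem}

\pf The first statement is Onsager's argument. Let $\tilde v=\eta*v*\eta$. By Newton's theorem, $v-\tilde v$ is nonnegative and integrable. Replacing $v$ by $\tilde v$ therefore lowers the two repulsive terms of $V$, and changes the attraction by at most $CN\|b\|_\infty$. Thus
\[
V\ge\frac12\iint\tilde v(x-y)\,\nu(dx)\nu(dy)-CN=\frac1{8\pi}\int|\cE|^2-CN .
\]

For the second statement let $\varrho_\alpha=(N_\alpha/Z_\alpha)b_\alpha(\cdot/\ell)$. With the coherent states $u_{x,k}(y)=\sqrt{\eta(y-x)}\,e^{ik\cdot y}$ of a fixed spin, put
\[
\Gamma_\alpha=(2\pi)^{-3}\iint_{|k|^3\le6\pi^2\varrho_\alpha(x)}|u_{x,k}\rangle\langle u_{x,k}|\,dx\,dk .
\]
Then $0\le\Gamma_\alpha\le1$ and $\tr\Gamma_\alpha=N_\alpha$. The density of $\Gamma_\alpha$ is $\varrho_\alpha*\eta$, which is supported in $\ell\Lambda_\alpha$, and its kinetic energy is at most $C\ell^3$.

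Lieb's variational principle \cite{Lieb} provides a mixed $N_\alpha$-electron state with one-body density matrix $\Gamma_\alpha$ whose Coulomb repulsion is at most the classical self-energy of its density. In the product of these states, $\langle V\rangle$ is at most the Coulomb energy of $\sum_\alpha\varrho_\alpha*\eta-b_\ell$. Since $|1-\widehat\eta(k)|\le C|k|$ and $N_\alpha/Z_\alpha-1=O(\ell^{-1})$, this energy is at most
\[
C\|b_\ell\|_2^2+C\ell^{-2}\ell^5\le C\ell^3 .
\]
The energy is affine in each factor, so some pure product state obeys the same bound. \eop

\end{document}
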